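\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\gd}{\nabla}
\newcommand{\pt}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Bernoulli free boundaries with arbitrary anisotropy]{Regularity of planar Bernoulli free boundaries with arbitrary anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that minimal supersolutions of the planar Bernoulli problem $|\nabla u|=Q(n)$ have $C^1$ free boundaries, up to tangential self-contact, for every upper semicontinuous anisotropy $Q$ between two positive constants. No flatness or convexity is assumed. The normal has the universal modulus of continuity $C/\log(1/r)$, which is optimal. The same conclusion holds for every homogenization limit of minimal supersolutions in every continuous periodic medium. When only finitely many directions are pinned, as in laminar media, the free boundary is $C^{1,1/2}$ and has locally finitely many facets. The $C^1$ theorem fails in dimension three, even for flat solutions.
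\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the anisotropic one-phase Bernoulli problem
\begin{equation}\label{e.main}
\begin{cases}
\Delta u=0 & \text{in }\{u>0\}\cap U,\\
|\gd u|=Q(n) & \text{on }\pt\{u>0\}\cap U.
\end{cases}
\end{equation}
Here $U\subset\R^2$ is open, $u\ge0$, and $n$ is the inner unit normal of $\{u>0\}$. An \emph{anisotropy} is any upper semicontinuous function
\[
Q:S^1\to[1,\Lambda].
\]
The lower bound $1$ is a normalization.

The problem models the contact line of a droplet advancing over a patterned surface. It arises from the periodic problem
\begin{equation}\label{e.periodic}
\Delta u_\ep=0\ \text{ in }\{u_\ep>0\},\qquad |\gd u_\ep|=q(x/\ep)\ \text{ on }\pt\{u_\ep>0\}
\end{equation}
as $\ep\to0$, with $Q(n)$ the largest slope that the medium can pin in direction $n$. Solutions are not unique, and the advancing droplet is the \emph{minimal supersolution}. Effective anisotropies can be discontinuous, and their discontinuities create facets \cite{CL,FS,F}. In experiments the droplets look like polygons \cite{RAEW}. One would like to know whether the limiting contact line can have corners, or worse singularities.

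The usual tools are not available. For general $Q$ there is no energy or monotonicity formula at hand, and the free boundary condition cannot be linearized. For an anisotropy with a single jump, Feldman and Huang \cite{FH} derived a gradient degenerate Neumann problem from the expansion of flat solutions, and proved optimal regularity for that model in the plane. They point out how little is known about \eqref{e.main} itself beyond convex geometry. We settle the regularity question for minimal supersolutions of \eqref{e.main} in the plane, the physical dimension, for all anisotropies.

\subsection{Main results}
Minimality is meant in the local sense of Definition~\ref{d.super}. This covers the least supersolution of the exterior problem in \cite{FH}, for any compact set carrying the Dirichlet data.

\begin{theorem}\label{t.main}
There are $r_0\in(0,\frac14)$ and $C$, depending only on $\Lambda$, with the following property. Let $u$ be a minimal supersolution of \eqref{e.main} in $B_1$ with $0\in\pt\{u>0\}$. After a rotation, $\{u>0\}$ coincides in $B_{r_0}$ with
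\[
\{x_2>f_+(x_1)\}\qquad\text{or with}\qquad\{x_2>f_+(x_1)\}\cup\{x_2<f_-(x_1)\},
\]
where $f_-\le f_+$ are $C^1$ functions on $(-r_0,r_0)$, $f_+(0)=f_+'(0)=0$, and
\begin{equation}\label{e.modulus}
|f_\pm'(s)-f_\pm'(t)|\le\frac{C}{\log(1/|s-t|)}.
\end{equation}
\end{theorem}

The second alternative describes two fronts about to merge. It cannot be omitted, since $|x_2|$ is a minimal supersolution for $Q\equiv1$.

The theorem also holds for limit shapes in periodic media. For this we do not need to know that the limit is unique, or that it is a minimal supersolution of \eqref{e.main}.

\begin{theorem}\label{t.periodic}
Let $q:\R^2\to[1,\Lambda]$ be continuous and $\Z^2$-periodic. Let $u$ be a locally uniform limit in $B_1$ of minimal supersolutions of \eqref{e.periodic} along a sequence $\ep\to0$, with $0\in\pt\{u>0\}$. Then $u$ satisfies the conclusion of Theorem~\ref{t.main}, with the same constants.
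\end{theorem}

Thus no periodic pattern produces a corner in the limit. Both theorems rest on a Liouville theorem, which also shows that $u_\ep$ is almost one-dimensional at all scales $\ep\ll r\ll1$ (Corollary~\ref{c.large}).

\begin{theorem}\label{t.liouville}
A minimal supersolution of \eqref{e.main} in $\R^2$ is constant or has the form
\begin{equation}\label{e.oneD}
\alpha(x\cdot n-s)_++\beta(t-x\cdot n)_+,\qquad n\in S^1,\quad t\le s,\quad\alpha,\beta\ge0 .
\end{equation}
\end{theorem}

For the anisotropies that motivated \cite{FH} we obtain more.

\begin{theorem}\label{t.laminar}
In Theorem~\ref{t.main}, suppose that $Q=1$ outside a finite set. Then $f_\pm\in C^{1,1/2}_{\rm loc}$, and $u$ is locally $C^{1,1/2}$ up to each graph from its positive side. Outside a locally finite set of points, each graph consists of analytic arcs on which $|\gd u|=1$ and of straight facets whose normal satisfies $Q(n)>1$.
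\end{theorem}

The modulus, the exponent and the dimension are all sharp.

\begin{proposition}\label{p.sharp}
Let $\Lambda>1$.
\begin{enumerate}
\item Let $\omega>0$ be nondecreasing with $\omega(r)\log(1/r)\to0$ as $r\to0$. There are a continuous anisotropy and a minimal supersolution whose free boundary normal does not have modulus of continuity $C\omega$ for any $C$.
\item For $Q(e_2)=\Lambda$ and $Q=1$ elsewhere, there is a minimal supersolution whose free boundary is not $C^{1,\alpha}$ for any $\alpha>\frac12$.
\item In $\R^3$ let $Q=\Lambda$ on $\{n_3=0\}$ and $Q=1$ elsewhere. There are minimal supersolutions in $B_1$, arbitrarily close to $(x_2)_+$ together with their free boundaries, whose free boundary has no tangent plane at $0$.
\end{enumerate}
\end{proposition}

We do not treat maximal subsolutions, nor the Neumann model of \cite{FH} in higher dimensions.

\subsection{Ideas of the proof}

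\subsubsection{Cutting the positivity set}
Take a chord of $\{u>0\}$ and solve the Dirichlet problem again, with value zero on the chord. By minimality, the new slope must reach the threshold $Q$ somewhere on the chord. On the other hand, the open mapping theorem shows that an entire supersolution which is harmonic where positive satisfies the free boundary inequality at every interior point. Applied to the function after the cut, this shows that the threshold is never reached. So the zero set of an entire minimal supersolution is convex, which gives Theorem~\ref{t.liouville}.

\subsubsection{The logarithmic modulus}
By compactness, $u$ has no critical points near the free boundary. In conformal coordinates the direction $\theta$ of $\gd u$ and $\rho=\log|\gd u|$ are conjugate harmonic functions, and $\rho$ is bounded. If the free boundary turns convexly through a direction $n$, a second cut finds an interior point where $\gd u$ has direction $n$ and length at least $Q(n)$. Follow the level curve of $\theta$ from there, with $\rho$ increasing. It can never return to the free boundary. Cauchy's theorem between two such curves bounds the convex turning at scale $r$ by $C/\log(1/r)$. The bound on concave turning follows from this one.

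\subsubsection{Periodic media}
The cut is carried out using only harmonic functions, radial barriers and two half-plane supersolutions. All of these are available in a periodic medium, so one proof gives both Theorem~\ref{t.main} and Theorem~\ref{t.periodic}.

\subsection{Motivations and literature}

\subsubsection{Pinning and facets}
Caffarelli and Lee \cite{CL} constructed plane-like solutions of \eqref{e.periodic} and found facets in convex limit shapes. Kim \cite{K} and Feldman \cite{F} developed the theory of the pinning interval. In a lattice model, Feldman and Smart \cite{FS} computed an anisotropy that jumps at every rational direction, and in $\R^3$ along great circles, as in Proposition~\ref{p.sharp}(3). They also proved a comparison principle in the plane. Feldman and Po\v{z}\'ar \cite{FP} studied the convex exterior problem for general $Q$. Theorem~\ref{t.laminar} is the nonlinear counterpart of the planar theorem in \cite{FH}. The exponent $\frac12$ also governs free boundaries constrained by a fixed obstacle \cite{CLS}.

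\subsubsection{Free boundary regularity}
Energy minimizers of the isotropic problem have smooth free boundaries in the plane \cite{AC}. The theory for viscosity solutions \cite{CS,DS} starts from a flat or Lipschitz free boundary and needs a regular free boundary condition. Without flatness, the closest result we know is due to Abedin, Feldman and Stinson \cite{AFS}. For isotropic Lipschitz coefficients $Q(x)$ in the plane, they show that each free boundary point of a minimal supersolution is regular or has only two-plane blow-ups. They use inner variations and the Weiss formula, which are not available here. For constant $Q$, our results add a description of the free boundary near the two-plane points. Minimality is essential for a uniform estimate, as rescalings of the double hairpin solution \cite{HHP} show.

\subsubsection{Origins of the tools}
The function $\theta+i\rho$ is the classical hodograph variable of free streamline theory \cite{BZ}. Lemma~\ref{l.constraint} is modeled on the bound $|\gd u|\le1$ for entire isotropic solutions, see \cite[Proposition A.5]{KW}. Lemma~\ref{l.chart} uses a simple form of Becker's univalence criterion \cite{B}. Planar topology replaces ellipticity in the $C^1$ theorems of Savin \cite{S} and De Silva and Savin \cite{DSS}, and our level curves play a similar role. That monotonicity and a bound on the conjugate function give a logarithmic modulus is familiar from Craig and Simon \cite{CrS}. The last step of Theorem~\ref{t.laminar} is Lewy's squaring argument, as used in \cite[Section 5]{FH}.

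\subsection{Outline}
Section~\ref{s.prelim} introduces a class of limit solutions that contains both kinds of solutions above. Section~\ref{s.lip} proves the basic gradient estimates and Section~\ref{s.cut} the cutting lemma. Theorem~\ref{t.liouville} is proved in Section~\ref{s.entire}, Theorem~\ref{t.main} in Section~\ref{s.C1}, Theorem~\ref{t.periodic} in Section~\ref{s.periodic} and Theorem~\ref{t.laminar} in Section~\ref{s.laminar}. Section~\ref{s.examples} contains the examples.

\section{Preliminaries}\label{s.prelim}

\subsection{Notations}
\begin{itemize}
\item We identify $\R^2$ with $\mathbb C$. For real $\xi$, $B_r^+(\xi)$ is the open upper half of the disc $B_r(\xi)$, and $B_r^+=B_r^+(0)$.
\item For a function $u\ge0$ on $U$ we write $\Omega=\{u>0\}$, $Z=\{u=0\}$ and $d(x)=\dist(x,Z)$.
\item $D_Q=\{tn:n\in S^1,\ 0\le t\le Q(n)\}$. These are exactly the compact sets that are star-shaped about $0$ and lie between $\overline B_1$ and $\overline B_\Lambda$.
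\item $L=6\Lambda$. A constant is \emph{universal} if it depends only on $\Lambda$.
\item $\psi_{y,r}(x)=r\log_+(|x-y|/r)$.
\end{itemize}

\subsection{Viscosity solutions}
A \emph{coefficient} on an open set $V$ is any function $q:V\times S^1\to[1,\Lambda]$. This includes both $Q(n)$ and $q(x/\ep)$. Touching is always meant locally.

\begin{definition}\label{d.super}
A \emph{$q$-supersolution} in $V$ is a continuous function $v\ge0$, superharmonic in $\{v>0\}$, with the following property. If a smooth $\varphi$ touches $v$ from below at a zero $x_0$ of $v$ and $p=\gd\varphi(x_0)\ne0$, then $|p|\le q(x_0,p/|p|)$. It is \emph{minimal} if no other $q$-supersolution lies below $v$ and equals $v$ outside a compact subset of $V$.
\end{definition}

For $q=Q$ the condition reads $\gd\varphi(x_0)\in D_Q$. Finite minima of supersolutions are supersolutions, and so are multiples by $t\in[0,1]$. A nonnegative $1$-Lipschitz function that is harmonic where positive, such as $\psi_{y,r}$, is a supersolution for every coefficient. If $\ell$ is affine and $\gd\ell\in D_Q$, then $\ell_+$ is a $Q$-supersolution.

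\begin{lemma}\label{l.glue}
Let $v$ be a $q$-supersolution in $V$, and let $G$ be open with $\overline G\subset V$. Let $F\in C(\overline G)$ be a $q$-supersolution in $G$ with $F\ge v$ on $\pt G$. Then the function equal to $\min\{v,F\}$ in $G$ and to $v$ elsewhere is a $q$-supersolution. In particular, if $v$ is minimal and $G$ is bounded, then $v\le F$ in $G$.
\end{lemma}

\begin{proof}
The new function is continuous, lies below $v$, and equals $v$ on $\pt G$. At points of $\pt G$ it therefore inherits the mean value inequality and the touching condition from $v$. Elsewhere it is locally a minimum of supersolutions.
\end{proof}

\begin{lemma}\label{l.stable}
Let $v_j\ge0$ be continuous and superharmonic where positive, and let $v_j\to v$ locally uniformly. Suppose a smooth $\varphi$ touches $v$ from below at a zero $x_0$, with $p=\gd\varphi(x_0)\ne0$. For $0<t<1$ there are a smooth $\chi$ with $\gd\chi(x_0)=tp$ and, for large $j$, zeros $x_j\to x_0$ of $v_j$ such that $v_j\ge\chi-\chi(x_j)$ in a fixed neighborhood of $x_0$.
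\end{lemma}

\begin{proof}
Put $\phi=\varphi-|x-x_0|^2$ and $\chi=t\phi+M\phi^2$, with $M$ so large that $\Delta\chi(x_0)>0$. On a small closed disc about $x_0$ we have $\Delta\chi>0$, $\chi\le\phi$ where $\phi\ge0$, and $\chi<0$ where $\phi<0$. So $\chi<v$ there except at $x_0$. Minimum points $x_j$ of $v_j-\chi$ on the disc thus tend to $x_0$. Since $\Delta\chi>0$, they are not in $\{v_j>0\}$ once they are interior.
\end{proof}

It follows that a locally uniform limit of $Q_j$-supersolutions is a $Q$-supersolution if $D_{Q_j}\to D_Q$ in Hausdorff distance. Likewise, supersolutions for a fixed continuous coefficient $q(x)$ are closed under such limits. The proof also shows that in these two cases it suffices to test with $\Delta\varphi(x_0)>0$, which is the customary definition.

\subsection{Limit solutions}

\begin{definition}\label{d.limit}
A $Q$-supersolution $u$ in $U$ is a \emph{limit solution} if the following holds. Let $V\Subset U$ be open, let $\sigma>0$, and let $\ell_i$ be finitely many affine functions with $\gd\ell_i\in D_Q\setminus\{0\}$. Then there are a coefficient $q$, a minimal $q$-supersolution $v$, and $q$-supersolutions $P_i$, all on $V$, such that
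\[
|u-v|\le\sigma\quad\text{and}\quad(\ell_i-\sigma)_+\le P_i\le(\ell_i+\sigma)_+\qquad\text{in }V.
\]
\end{definition}

A minimal $Q$-supersolution is a limit solution: take $q=Q$, $v=u$ and $P_i=(\ell_i)_+$. The class is invariant under $u\mapsto u(x_0+r\,\cdot)/r$, and under rotations if $Q$ is rotated too.

\section{Lipschitz regularity and the gradient constraint}\label{s.lip}

The first lemma is standard.

\begin{lemma}\label{l.lip}
Let $u$ be a supersolution in $U$ for some coefficient. Let $x\in\Omega$ and $d=d(x)<\infty$, with $\overline B_d(x)\subset U$.
\begin{enumerate}
\item If $u$ is harmonic in $\Omega$, then $|\gd u(x)|\le2u(x)/d\le L$.
\item Minimal supersolutions and limit solutions are harmonic where positive, and satisfy $u(x)\ge d/20$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Harnack's inequality gives the first bound, and also $u(x)/3\le u\le3u(x)$ on $\overline B_{d/2}(x)$. By the maximum principle in the annulus, $\frac{u(x)}{3\log2}\log\frac{d}{|y-x|}$ touches $u$ from below at a zero on $\pt B_d(x)$. Hence $u(x)\le3\Lambda d$.

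(2) Let $u$ be minimal. Lemma~\ref{l.glue}, applied to harmonic replacements, shows that $u$ is harmonic in $\Omega$. If $u(x)<d/20$, then $u\le 3u(x)<\frac d4\log2=\psi_{x,d/4}$ on $\pt B_{d/2}(x)$. Lemma~\ref{l.glue} gives $u(x)=0$, which is false. Both properties pass to limit solutions, by using discs of radius slightly less than $d$.
\end{proof}

In particular, in case (1), if $B_R\subset U$ and $u(0)=0$, then $u$ is $L$-Lipschitz in $B_{R/2}$.

\begin{lemma}\label{l.compact}
Let $u_j$ be limit solutions in $B_{R_j}$, $R_j\to\infty$, with anisotropies $Q_j\le\Lambda$. Suppose each has a zero in $\overline B_1$. Then a subsequence converges locally uniformly to a limit solution in $\R^2$.
\end{lemma}

\begin{proof}
Along a subsequence $u_j\to u$ by Lemma~\ref{l.lip}, and $D_{Q_j}$ converges in Hausdorff distance to some $D_Q$. By Lemma~\ref{l.stable}, $u$ is a $Q$-supersolution. On a bounded set, an affine function with gradient in $D_Q$ is a uniform limit of affine functions with gradients in $D_{Q_j}$. So Definition~\ref{d.limit} for $u_j$, with $\sigma/2$ and $j$ large, supplies the required $q$, $v$ and $P_i$.
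\end{proof}

The next lemma is the first that uses the dimension.

\begin{lemma}[Gradient Constraint]\label{l.constraint}
Let $u$ be a $Q$-supersolution in $U$ that is harmonic in $\Omega$.
\begin{enumerate}
\item If $U=\R^2$ and $Z\ne\emptyset$, then $\gd u\in D_Q$ throughout $\Omega$.
\item For any $U$, if $x_j\in\Omega$ converge to a point of $Z$ and $\gd u(x_j)\to p$, then $p\in D_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the class of all functions as in (1), and set
\[
K=\{0\}\cup\{\gd w(x):w\in\mathcal E,\ w(x)>0\}\subset\overline B_L .
\]
This set is closed. Indeed, suppose $\gd w_j(x_j)\to p\ne0$. Translate and rescale so that $x_j=0$ is at distance $1$ from the zero set of $w_j$. By Lemmas~\ref{l.lip} and~\ref{l.stable}, a subsequence converges to some $w\in\mathcal E$ with $w(0)\ge|p|/2$ and $\gd w(0)=p$. The same rescaling shows that $p\in K$ in (2). It remains to prove $K\subset D_Q$.

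Suppose not. Since $K$ is compact and $D_Q$ is star-shaped, there is $p\in K\setminus D_Q$ with $tp\notin K$ for all $t>1$. Write $p=\gd w(x)$, and let $\Omega_0$ be the component of $\{w>0\}$ containing $x$. The map $\gd w$ is antiholomorphic on $\Omega_0$, and $p$ is not an interior point of its image. So it is constant, and $w$ equals an affine function $\ell$ on $\Omega_0$. As $\ell=0$ on $\pt\Omega_0$, we have $\Omega_0=\{\ell>0\}$. Then $\ell$ touches $w$ from below at a zero, so $p\in D_Q$. This is a contradiction.
\end{proof}

\section{Cutting the positivity set}\label{s.cut}

In this section $u$ is a limit solution in $U$.

\begin{definition}\label{d.cut}
A \emph{cut} with normal $n\in S^1$ is a pair $(G,S)$. Here $G\Subset U$ is an open subset of $\Omega$, and $S\subset G$ is a nonempty finite union of open segments on one line perpendicular to $n$. Each endpoint $a$ of each segment $I$ must satisfy:
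\begin{itemize}
\item[(C1)] $a\in Z$, and the points of $\pt G$ near $a$ lie in $Z$;
\item[(C2)] $G$ contains an open circular sector with vertex $a$ and axis along $I$;
\item[(C3)] $u(x)=o(|x-a|)$ as $x\to a$ along some line $T\ni a$ not parallel to $I$.
\end{itemize}
We also require an exterior disc to $G$ at each point of $\pt G\setminus Z$.
\end{definition}

The \emph{cut function} is the solution $w\in C(\overline G)$ of
\[
\Delta w=0\ \text{ in }G\setminus S,\qquad w=u\ \text{ on }\pt G,\qquad w=0\ \text{ on }S .
\]
It exists because the Perron solution satisfies $0\le w\le u$, hence is continuous at points of $Z$, while all other boundary points are regular. By reflection, $w$ is smooth up to $S$ from each side. Its \emph{slopes} are
\[
m_\pm(x)=\lim_{t\to0^+}\frac{w(x\pm tn)}{t},\qquad x\in S .
\]

\begin{lemma}[Cutting Lemma]\label{l.cut}
For every cut, $m_\pm$ tend to $0$ at the endpoints of $S$. Moreover, there is $x\in S$ with $m_+(x)\ge Q(n)$ or $m_-(x)\ge Q(-n)$.
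\end{lemma}

\begin{proof}
We may assume $n=e_2$ and $S\subset\{x_2=0\}$.

\emph{Step 1: the endpoints.} Fix $I$, $a$ and $T$ as in the definition. Extend $w$ by zero outside $G$. By (C1), near $a$ this extension is continuous and subharmonic, and it is at most $u$. Let $\Sigma$ be either of the two small circular sectors with vertex $a$ between $I$ and a ray of $T$. Its opening $\beta$ is less than $\pi$. Given $\delta>0$, by (C3) we can choose its radius so that $w\le\delta|x_2|$ on both straight sides. The harmonic measure of the circular side is $O(|x-a|^{\pi/\beta-1}|x_2|)$ as $x\to a$. Since $\delta$ is arbitrary, the maximum principle gives
\begin{equation}\label{e.tip}
w(x)=o(|x_2|)\qquad\text{as }x\to a\text{ in }\Sigma .
\end{equation}
This proves the first assertion. Suppose the second one fails. As $Q\ge1$ and the slopes are continuous, there is $\eta>0$ with
\[
m_\pm\le Q(\pm e_2)-3\eta\qquad\text{on }S .
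\]

\emph{Step 2: shortening the cut.} For small $r$, let $S_r$ be the compact set obtained by removing an open piece of length $r$ from both ends of each segment. Let $Y_r$ be the set of endpoints of $S_r$. By (C2) and \eqref{e.tip}, there is $\kappa\in(0,\frac14)$ such that for small $r$ the discs $\overline B_{2\kappa r}(y)$, $y\in Y_r$, lie in $G$, and $w=o(r)$ on them as $r\to0$.

In $G$ we have $\Delta w=(m_++m_-)\mathcal H^1|_S$. Let $e$ be the Green potential of the measure $(m_++m_-)\mathcal H^1|_{S\setminus S_r}$ in the complement of $S_r$ in the Riemann sphere. Then
\[
W=w+e
\]
is continuous on $\overline G$, harmonic in $G\setminus S_r$, and zero on $S_r$. We claim that $0\le e\le o(r)$ uniformly. The Green function $g$ of the complement of $[1,2]$ satisfies $g(x,t)\le C+\log_+\frac1{|x-t|}$ for $t\in(0,1)$, so $\int_0^1g(x,t)\,dt$ is bounded. By domain monotonicity and scaling, each removed piece contributes to $e$ at most $Cr$ times the supremum of $m_++m_-$ on that piece. Step 1 gives the claim.

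Let $S'=S_{(1+\kappa/2)r}$. About each point of $S'$, the function $e$ is harmonic in the two half-discs of radius $\kappa r/2$ and vanishes on their diameter. So its slopes on $S'$ are $o(1)$ uniformly. Fix $r$ so small that the slopes of $W$ on $S'$ are at most $Q(\pm e_2)-2\eta$, and
\begin{equation}\label{e.discs}
W\le\tfrac12\kappa r\log2\qquad\text{on }\overline B_{2\kappa r}(y),\quad y\in Y_r .
\end{equation}
Then fix $\tau\in(0,\kappa r/2)$ so small that the union of rectangles $\Rc=\{x+te_2:x\in S',\ |t|\le\tau\}$ lies in $G$, and
\begin{equation}\label{e.sides}
W(x\pm\tau e_2)\le(Q(\pm e_2)-\eta)\tau\qquad\text{for }x\in S' .
\end{equation}
The small discs $B_{\kappa r}(y)$ cover $S_r\setminus S'$ and the vertical sides of $\Rc$.

\emph{Step 3: the barrier.} Choose $\sigma>0$ with $4\sigma<\eta\tau$, $2\sigma<\kappa r\log2$ and $\sigma<\max_{S_r}u$. Apply Definition~\ref{d.limit} with $V\supset\overline G$ and $\ell_\pm=\pm Q(\pm e_2)x_2-2\sigma$, obtaining $q$, $v$ and $P_\pm$. The supports of $P_\pm$ are disjoint. So $P=P_++P_-$ is a $q$-supersolution, and it vanishes near $\{x_2=0\}$. For $x\in\overline G$ let $F(x)$ be the least of the numbers
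\[
W(x)+\sigma,\qquad P(x)\ \text{ if }x\in\Rc,\qquad\psi_{y,\kappa r}(x)\ \text{ if }x\in\overline B_{2\kappa r}(y),\ y\in Y_r .
\]
Then $F$ vanishes near $S_r$ and near the vertical sides of $\Rc$. On the horizontal sides, $P>W+\sigma$ by \eqref{e.sides}. On $\pt B_{2\kappa r}(y)$, $\psi_{y,\kappa r}>W+\sigma$ by \eqref{e.discs}. Thus near each point of $G$ the function $F$ is zero or a finite minimum of $q$-supersolutions. It is therefore a $q$-supersolution in $G$, continuous on $\overline G$.

On $\pt G$ we have $F=W+\sigma\ge u+\sigma\ge v$. Lemma~\ref{l.glue} gives $v=0$ on $S_r$. So $u\le\sigma$ on $S_r$, contrary to the choice of $\sigma$.
\end{proof}

\section{Classification of entire solutions}\label{s.entire}

The following statement contains Theorem~\ref{t.liouville}.

\begin{theorem}\label{t.entire}
A limit solution in $\R^2$ is constant or has the form \eqref{e.oneD}.
\end{theorem}

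\begin{proof}
We may assume that $Z$ and $\Omega$ are nonempty. We first show that $Z$ is convex. Suppose it is not. The Bunt--Motzkin theorem \cite[Section 1.2]{Sch} says that a closed set is convex if every point has a unique nearest point in it. So there is an open disc $B\subset\Omega$ with two distinct points $a,b\in\pt B\cap Z$. Let $S$ be the open segment between them. We may assume $S\subset\{x_2=0\}$.

\emph{Step 1: $(\Omega\cap B_R,S)$ is a cut for large $R$.} Only (C3) needs proof. Let $\nu$ be the inner normal of $B$ at $a$. Since $u(a+t\nu)\le Lt$, the Poisson formula and Fatou's lemma give
\[
\int_{\pt B}\frac{u(y)}{|y-a|^2}\,d\mathcal H^1(y)<\infty .
\]
Suppose $u(y_j)\ge\delta|y_j-a|>0$ for some $\delta>0$ and points $y_j\to a$ on $\pt B$. By the Lipschitz bound, the arcs of length $\delta|y_j-a|/L$ about $y_j$ each contribute a fixed positive amount to the integral. This is impossible. So $u=o(|y-a|)$ on $\pt B$, hence also on the tangent line at $a$. The same holds at $b$.

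Let $w_R$ be the cut functions for $R\ge R_0$, extended by zero on $Z$. They are at most $u$, so they decrease with $R$. The limit $w$ is continuous on $\R^2$, harmonic in $\Omega\setminus S$, and zero on $Z\cup S$. By reflection, the slopes $m_\pm^R$ decrease to the slopes $m_\pm$ of $w$, locally uniformly on $S$. The slopes are bounded, by the first part of Lemma~\ref{l.cut} for $R_0$.

\emph{Step 2: the gradient of $w$.} Define $\tilde Q(\pm e_2)=\max\{Q(\pm e_2),\sup_Sm_\pm\}$ and $\tilde Q=Q$ elsewhere. This is an anisotropy, with a possibly larger $\Lambda$. Let $\varphi$ touch $w$ from below at a zero $x_0$.
\begin{itemize}
\item If $x_0\in Z$, then $\varphi$ also touches $u$, so $\gd\varphi(x_0)\in D_Q$.
\item If $x_0\in S$, then $\gd\varphi(x_0)=te_2$ with $-m_-(x_0)\le t\le m_+(x_0)$.
\item If $x_0\in\Omega\setminus S$, then $w$ vanishes near $x_0$, so $\gd\varphi(x_0)=0$.
\end{itemize}
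Thus $w$ is a $\tilde Q$-supersolution. By Lemma~\ref{l.constraint}, $\gd w\in D_{\tilde Q}\subset D_Q\cup\R e_2$ in $\{w>0\}$.

\emph{Step 3: $m_\pm<Q(\pm e_2)$ on $S$.} We treat $m=m_+(x_0)$, and may assume $m>0$. Then $w>0$ in the component $\Omega^+$ of $\Omega\setminus S$ that contains $B\cap\{x_2>0\}$.

Suppose $\gd w$ is not constant on $\Omega^+$. Then $\gd w(\Omega^+)$ is an open subset of $D_Q\cup\R e_2$. Since $D_Q$ is closed, it lies in $D_Q$. Near $x_0$, extend $w$ from above by odd reflection. The gradient of the extension is an open map, so it takes a value $m'e_2$ with $m'>m$ at some point near $x_0$. By symmetry we may take this point in $\{x_2\ge0\}$. Hence $m'e_2\in\overline{\gd w(\Omega^+)}\subset D_Q$, and $m<Q(e_2)$.

Suppose instead that $\gd w$ is constant on $\Omega^+$. Then $w=mx_2$ there, $\Omega^+=\{x_2>0\}$, and $\{x_2=0\}\setminus S\subset Z$. The harmonic function $u-w$ is positive in $\Omega^+$. Take a point of the axis outside $\overline S$. By Hopf's lemma, $m'x_2$ touches $u$ from below there for some $m'>m$. Again $m<Q(e_2)$.

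\emph{Step 4: conclusion.} Near $a$ and $b$ we have $m_\pm^R\le m_\pm^{R_0}<1$. On the remaining compact part of $S$, Step 3 gives $m^R_\pm<Q(\pm e_2)$ for large $R$. This contradicts Lemma~\ref{l.cut}. Hence $Z$ is convex.

If $Z$ had two nonparallel supporting lines, $\Omega$ would contain an infinite sector of opening $\beta>\pi$. Map the sector to a half-plane and use Harnack's inequality. At large distance $r$ from the vertex along the bisector, this gives $u\le Cr^{\pi/\beta}$. But $u\ge r/20$ there by Lemma~\ref{l.lip}. So $Z$ is a half-plane, a strip or a line. A positive harmonic function in a half-plane that vanishes on the boundary is linear, which gives \eqref{e.oneD}.
\end{proof}

\begin{corollary}\label{c.flat}
For each $\eta>0$ there is $N=N(\eta,\Lambda)$ with the following property. If $u$ is a limit solution in $U$, $x\in\Omega$, $d(x)<\infty$ and $B_{Nd(x)}(x)\subset U$, then
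\[
|\gd u(x)|\ge\tfrac1{40}\qquad\text{and}\qquad u(x)|D^2u(x)|\le\eta .
\]
\end{corollary}

\begin{proof}
Otherwise take counterexamples with $N\to\infty$, scaled so that $x=0$ and $d(0)=1$. By Lemma~\ref{l.compact} a subsequence converges, smoothly in $B_1$, to an entire limit solution $u$. It has $u(0)\ge\frac1{20}$ and $d(0)=1$. By Theorem~\ref{t.entire}, $u$ is affine in $B_1$ with $|\gd u|=u(0)$. This is a contradiction.
\end{proof}

\section{\texorpdfstring{$C^1$}{C1} regularity of the free boundary}\label{s.C1}

The following statement contains Theorem~\ref{t.main}.

\begin{theorem}\label{t.limit}
The conclusion of Theorem~\ref{t.main} holds for every limit solution in $B_1$ with $0\in\pt\Omega$.
\end{theorem}

By scaling we may assume that $u$ is a limit solution in $B_M$, where $M$ is a large universal constant. Lemma~\ref{l.lip} and Corollary~\ref{c.flat} then give
\begin{equation}\label{e.setup}
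\tfrac1{40}\le|\gd u|\le L,\qquad40^3\,u|D^2u|\le\tfrac1{8L}\qquad\text{in }\Omega\cap B_{500}.
\end{equation}
Since $d\le20u$, they also show that $u|D^2u|\to0$ uniformly as $u\to0$ in this set.

\subsection{Conformal coordinates}
We write $\zeta=\xi+i\tau$.

\begin{lemma}\label{l.chart}
Let $x_0\in\Omega\cap B_1$ with $u(x_0)\le1$. There is a holomorphic map $\Phi:B_3^+\to\Omega\cap B_{500}$ with $\Phi(iu(x_0))=x_0$, $u(\Phi(\zeta))=\tau$, and
\begin{equation}\label{e.bilip}
\tfrac1{2L}|\zeta_1-\zeta_2|\le|\Phi(\zeta_1)-\Phi(\zeta_2)|\le40|\zeta_1-\zeta_2| .
\end{equation}
It extends to the closed half-disc and maps the diameter into $Z$.
\end{lemma}

\begin{proof}
Near $x_0$ let $\Psi$ be holomorphic with $\im\Psi=u$ and $\re\Psi(x_0)=0$. The derivative $\Psi'=\pt_2u+i\pt_1u$ is defined on all of $\Omega$. The local inverse $\Phi$ solves $\Phi'=1/\Psi'(\Phi)$. Continue it along any segment in $B_{10}^+$ starting at $iu(x_0)$. We have $u\circ\Phi=\tau$ and $|\Phi'|\le40$, so $\Phi$ stays in a compact subset of $\Omega\cap B_{500}$. It therefore extends to the convex set $B_{10}^+$. By \eqref{e.setup},
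\[
\tfrac1L\le|\Phi'|\le40,\qquad\tau|\Phi''|\le\eta_0:=\tfrac1{8L}.
\]
Let $\zeta_1,\zeta_2\in B_3^+$, $r=|\zeta_1-\zeta_2|$ and $\zeta_j^*=\zeta_j+ir$. Taylor's formula gives
\[
|\Phi(\zeta_j)-\Phi(\zeta_j^*)+ir\Phi'(\zeta_j^*)|\le\int_0^rt\,|\Phi''(\zeta_j+it)|\,dt\le\eta_0r .
\]
On the segment from $\zeta_1^*$ to $\zeta_2^*$ we have $|\Phi''|\le\eta_0/r$. Together these give
\[
|\Phi(\zeta_2)-\Phi(\zeta_1)-\Phi'(\zeta_1^*)(\zeta_2-\zeta_1)|\le4\eta_0r=\tfrac r{2L},
\]
and \eqref{e.bilip} follows.
\end{proof}

Fix such a $\Phi$ and write $\Phi'=e^{ih}$, with $h=\theta+i\rho$ holomorphic. With $A=\log\max\{40,L\}$,
\begin{equation}\label{e.hodograph}
\gd u\circ\Phi=e^{\rho}\,ie^{i\theta},\qquad|\rho|\le A,\qquad|h'(\zeta)|\le\frac{\ep(\tau)}{\tau},
\end{equation}
where $0<\ep(\tau)\to0$ as $\tau\to0$. Call $\zeta\in B_3^+$ \emph{steep} if $e^{\rho(\zeta)}\ge Q(ie^{i\theta(\zeta)})$.

\subsection{Steep points}
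We show that a convex bend produces a steep point, and that nearby steep points have almost the same direction.

\begin{lemma}\label{l.pocket}
Let $\Rc=(\xi_1,\xi_2)\times(0,\tau)\subset B_3^+$ and $n\in S^1$. Suppose the minimum of $n\cdot\Phi$ over $\overline\Rc$ is not attained on the closed left, right or top side. Then $\Rc$ contains a steep point at which $ie^{i\theta}=n$.
\end{lemma}

\begin{proof}
Let $H=\Phi(\Rc)$, and let $s_0$ be the minimum. Choose $s_1>s_0$ below the minimum over the three sides. Then the points of $\pt H$ with $x\cdot n\le s_1$ lie in $\Phi((\xi_1,\xi_2))\subset Z$. The line $\{x\cdot n=s_1\}$ meets the connected set $H$. So the maximum of $u$ over its intersection with $\overline H$ is positive and is attained at some $x^*\in H$. Write $u(x^*)=\mu(s_1-s_0)$. By the maximum principle,
\[
u\le\mu(x\cdot n-s_0)\qquad\text{in }G=H\cap\{x\cdot n<s_1\}.
\]
Equality holds at $x^*$, so $\gd u(x^*)=mn$ with $m\ge\mu$. It suffices to show that $\mu\ge Q(n)$.

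Suppose $\mu<Q(n)$. The function $\xi\mapsto n\cdot\Phi(\xi)$ is Lipschitz. It therefore maps to a null set the points where $\Phi|_\R$ is not differentiable or $n\cdot\frac{d}{d\xi}\Phi=0$. Choose $s\in(s_0,s_1)$ outside this null set, so close to $s_0$ that
\[
\mu'=\mu\,\frac{s_1-s_0}{s_1-s}<Q(n).
\]
The line $\{x\cdot n=s\}$ meets $\pt H$ in finitely many points. At each of them the curve $\Phi|_\R$ has a tangent line $T$ transversal to it. So $S=H\cap\{x\cdot n=s\}$ is a nonempty finite union of open segments.

The pair $(G,S)$ is a cut. Condition (C1) and the exterior disc condition are clear. Let $a$ be an endpoint. Points $x\in T$ are within $o(|x-a|)$ of $Z$, which gives (C3). By \eqref{e.bilip}, points $x\in\pt H$ are within $o(|x-a|)$ of $T$. So a small thin sector about the segment misses $\pt H$, which gives (C2).

By the maximum principle in $G\setminus S$, the cut function is at most $\mu'(x\cdot n-s)_+$. Thus $m_+\le\mu'<Q(n)$ and $m_-=0$. This contradicts Lemma~\ref{l.cut}.
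\end{proof}

We will use Cauchy's theorem in the following form. Let $\zeta-\zeta_0=e^{s+i\phi}$ with $0\le\phi\le\pi$. Taking the real part of $\oint h\,d\zeta/(\zeta-\zeta_0)=0$ gives
\begin{equation}\label{e.cauchy}
\oint\theta\,ds=\oint\rho\,d\phi
\end{equation}
for every closed rectifiable path in $B_3^+\cap\{\tau\ge\im\zeta_0\}$ that avoids $\zeta_0$.

\begin{lemma}\label{l.rays}
Let $|\xi_0|\le2$ and $r\le\frac1{16}$. If $\zeta_1,\zeta_2\in B_{2r}^+(\xi_0)$ are steep, then
\[
|\theta(\zeta_1)-\theta(\zeta_2)|\le\frac{20\pi A}{\log(1/r)} .
\]
\end{lemma}

\begin{proof}
We may assume $h$ is not constant. Let $\gamma_j:[0,t_j)\to B_1^+(\xi_0)$ be a maximal path with
\[
\gamma_j(0)=\zeta_j,\qquad h(\gamma_j(t))=h(\zeta_j)+it .
\]
At a critical point of $h$ we continue along any branch. Then $0<t_j\le2A$.

As $t\to t_j$ the path has no accumulation point $\zeta^*$ in $B_1^+(\xi_0)$. Otherwise, since $h\ne h(\zeta^*)$ on small circles about $\zeta^*$, it would converge to $\zeta^*$ and could be continued. Nor can it accumulate on the real axis. Indeed, along the path $\gd u\circ\Phi$ tends to $e^{t_j}\gd u(\Phi(\zeta_j))$. This vector is outside $D_Q$ because $\zeta_j$ is steep, and Lemma~\ref{l.constraint}(2) applies. Hence $\gamma_j$ contains a compact piecewise smooth arc from $|\zeta-\xi_0|=2r$ to $|\zeta-\xi_0|=\frac12$.

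Join the two arcs along these two half-circles and apply \eqref{e.cauchy} with $\zeta_0=\xi_0$. Since $\theta$ is constant on $\gamma_j$, the left side is $\pm(\theta(\zeta_1)-\theta(\zeta_2))\log\frac1{4r}$. On the right side, each circular arc contributes at most $\pi A$. Since $\rho$ is monotone on $\gamma_j$, integration by parts bounds the contribution of that arc by
\[
\bigl|[\rho\phi]\bigr|+\int\phi\,|d\rho|\le4\pi A .
\]
The total is at most $10\pi A$, and $\log\frac1{4r}\ge\frac12\log\frac1r$.
\end{proof}

\subsection{Turning estimates}
Write $\theta_\tau(\xi)=\theta(\xi+i\tau)$ for the tangent angle of the level curve $\{u=\tau\}$. Put $C_1=100\pi A$.

\begin{lemma}[Convex Turning]\label{l.convex}
Let $r\le e^{-C_1}$. For all sufficiently small $\tau$,
\[
\theta_\tau(\xi_2)-\theta_\tau(\xi_1)\le\frac{C_1}{\log(1/r)}\qquad\text{if }\xi_1,\xi_2\in[-2,2]\text{ and }0\le\xi_2-\xi_1\le r .
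\]
\end{lemma}

\begin{proof}
Let $\delta=C_1/\log(1/r)\le1$. Take $\tau\le r$ so small that
\begin{equation}\label{e.tau}
\delta\sin(\delta/6)>240L\,\ep(\tau),
\end{equation}
and suppose the inequality fails. After shrinking the interval, we have $\theta_\tau(\xi_1)=t_0$, $\theta_\tau(\xi_2)=t_0+\delta$, and $t_0\le\theta_\tau\le t_0+\delta$ in between. Let $\Rc=(\xi_1,\xi_2)\times(0,\tau)$. Let $t$ be $t_0+\delta/3$ or $t_0+2\delta/3$, and put $n=ie^{it}$ and $g=n\cdot\Phi$. Then
\[
\pt_\xi g=|\Phi'|\sin(\theta-t),\qquad\pt_\tau g=|\Phi'|\cos(\theta-t).
\]
On the top side $\pt_\tau g>0$, so the minimum of $g$ over $\overline\Rc$ is not attained there.

By \eqref{e.hodograph}, $\theta_\tau\le t_0+\delta/6$ on an initial piece of the top side of length $\delta\tau/(6\ep(\tau))$. On this piece $\pt_\xi g\le-L^{-1}\sin(\delta/6)$. By \eqref{e.tau}, $g$ drops by more than $40\tau$ along it. On the left side $g$ varies by at most $40\tau$, so the minimum is not attained there either. The right side is symmetric.

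Lemma~\ref{l.pocket} gives a steep point in $\Rc\subset B_{2r}^+(\xi_1)$ with $\theta\equiv t\pmod{2\pi}$, for each of the two values of $t$. The values of $\theta$ at these points differ by at least $\delta/3$. This contradicts Lemma~\ref{l.rays}.
\end{proof}

\begin{proposition}\label{p.tangent}
As $\tau\to0$, the functions $e^{i\theta_\tau}$ converge uniformly on $[-1,1]$ to a function $\mathbf t$. The curve $\Phi([-1,1])$ is a $C^1$ arc with unit tangent $\mathbf t$, and
\[
|\mathbf t(\xi_1)-\mathbf t(\xi_2)|\le\frac{5C_1}{\log(1/r)}\qquad\text{if }|\xi_1-\xi_2|\le r\le e^{-2C_1}.
\]
\end{proposition}

\begin{proof}
Fix such an $r$, and let $\xi_1,\xi_2\in[-1,1]$ with $0\le\xi_2-\xi_1\le r$. Apply Lemma~\ref{l.convex} with $\sqrt r$ in place of $r$ to the intervals $[\xi_1-s,\xi_1]$ and $[\xi_2,\xi_1+s]$. For small $\tau$ and all $s\in(r,\sqrt r)$ we get
\[
\theta_\tau(\xi_1-s)-\theta_\tau(\xi_1+s)\ge\theta_\tau(\xi_1)-\theta_\tau(\xi_2)-\frac{4C_1}{\log(1/r)} .
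\]
On the other hand, \eqref{e.cauchy} on the boundary of a half-annulus about $\xi_1+i\tau$ gives
\[
\int_r^{\sqrt r}\bigl(\theta_\tau(\xi_1-s)-\theta_\tau(\xi_1+s)\bigr)\frac{ds}{s}\le2\pi A .
\]
Hence $\theta_\tau(\xi_1)-\theta_\tau(\xi_2)\le(4C_1+4\pi A)/\log(1/r)$. Together with Lemma~\ref{l.convex},
\[
\limsup_{\tau\to0}\ \sup_{|\xi_1-\xi_2|\le r}|\theta_\tau(\xi_1)-\theta_\tau(\xi_2)|\le\frac{5C_1}{\log(1/r)} .
\]
By the Arzel\`a--Ascoli theorem, every sequence $\tau\to0$ has a subsequence along which $e^{i\theta_\tau}$ converges uniformly to some $\mathbf t$ with the stated modulus. We may also assume that $|\Phi'(\cdot+i\tau)|$ converges weakly-$*$ to some $J$ with $1/L\le J\le40$. Then $\frac d{d\xi}\Phi(\xi)=J\mathbf t$ almost everywhere. This identifies $\mathbf t$ as the derivative of the curve with respect to arc length. In particular $\mathbf t$ does not depend on the subsequence.
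\end{proof}

\subsection{The local structure}

\begin{proof}[Proof of Theorem~\ref{t.limit}]
Let $r_1$ be small and universal, and let $x_0\in\Omega\cap B_{r_1/100}$. Take $\Phi$ from Lemma~\ref{l.chart}. Then $H=\Phi(B_3^+)$ is a Jordan domain. We have $|\Phi(0)|\le|x_0|+40u(x_0)\le Lr_1$. By \eqref{e.bilip}, $|\Phi(\zeta)|>r_1$ when $|\zeta|\ge4L^2r_1$. So $\pt H\cap B_{r_1}$ lies on the arc
\[
\Gamma=\Phi([-4L^2r_1,4L^2r_1])\subset Z,
\]
whose endpoints are outside $\overline B_{r_1}$. By Proposition~\ref{p.tangent}, for small $r_1$ this arc is a $C^1$ graph with slope at most $\frac1{100}$ in suitable coordinates. It meets $B_{r_1/100}$, because $x_0\in H$ and $0\notin H$. Thus it divides $B_{r_1}$ into two pieces. By the Jordan curve theorem exactly one of them lies in $H$. That piece is the component of $\Omega\cap B_{r_1}$ containing $x_0$. It contains a cap $B_{r_1}\cap\{x\cdot\nu>r_1/40\}$, where the unit vector $\nu$ is vertical in the graph coordinates.

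Two such caps can be disjoint only if $|\nu+\nu'|\le\frac1{20}$. So at most two components of $\Omega\cap B_{r_1}$ meet $B_{r_1/100}$. One of them has $0$ on its boundary. Rotate so that its inner normal there is $e_2$. It is then the region above a graph $f_+$. The other one, if present, is the region below a graph $f_-$. Both slopes are at most $\frac1{10}$, and $f_-\le f_+$ for $|x_1|<r_1/100$ because the components are disjoint. On each graph the parameters $\xi$ and $x_1$ are bi-Lipschitz equivalent. Proposition~\ref{p.tangent} therefore gives \eqref{e.modulus}. Undoing the scaling changes only the universal constants.
\end{proof}

\section{Limit shapes in periodic media}\label{s.periodic}

Let $q$ be as in Theorem~\ref{t.periodic}. The next proposition follows the plane-like construction of \cite{CL,K,F}. We include a proof of the form we need. Together with Theorem~\ref{t.limit}, it proves Theorem~\ref{t.periodic}.

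\begin{proposition}\label{p.periodic}
There is an anisotropy $Q$ with the following property. Let $\ep_j\to0$ and $y_j\in\R^2$. Let $u_j$ be minimal supersolutions for the coefficients $q(y_j+x/\ep_j)$, converging locally uniformly in $U$ to $u$. Then $u$ is a limit solution with anisotropy $Q$.
\end{proposition}

\begin{proof}
Let $D_0$ be the set of $p$ for which there are a $q$-supersolution $P$ on $\R^2$ and a constant $C$ with
\begin{equation}\label{e.planelike}
(p\cdot y-C)_+\le P(y)\le(p\cdot y+C)_+ .
\end{equation}
This set is star-shaped and contains $\overline B_1$. Lemma~\ref{l.stable}, applied to $P(Ry)/R$ as $R\to\infty$, shows that $D_0\subset\overline B_\Lambda$. Define $Q$ by $D_Q=\overline{D_0}$.

Given an affine $\ell$ with $\gd\ell\in D_Q\setminus\{0\}$, take $p\in D_0$ close to $\gd\ell$. Choose $k_j\in\Z^2$ with $\ep_jp\cdot(y_j+k_j)\to\ell(0)$. For large $j$, the functions $u_j$ and $\ep_jP(y_j+k_j+x/\ep_j)$ are as required in Definition~\ref{d.limit}.

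It remains to show that $u$ is a $Q$-supersolution. Let $\varphi$ touch $u$ from below at a zero $x_0$, with $\gd\varphi(x_0)\ne0$. Let $p=t\gd\varphi(x_0)$ with $0<t<1$. It suffices to prove $p\in D_0$. Take $\chi$ and $x_j$ from Lemma~\ref{l.stable}. Choose $z_j\in[0,1]^2$ congruent to $y_j+x_j/\ep_j$ modulo $\Z^2$. The functions
\[
y\mapsto\ep_j^{-1}u_j(x_j+\ep_j(y-z_j))
\]
are $q$-supersolutions that vanish at $z_j$. By Lemma~\ref{l.lip}, a subsequence converges to an $L$-Lipschitz $q$-supersolution $w$ on $\R^2$, with $z_j\to z$. The inequality $u_j\ge\chi-\chi(x_j)$ gives
\[
w(z)=0,\qquad w(y)\ge(p\cdot(y-z))_+ .
\]
Let $W=\inf\{w(\cdot+k):k\in\Z^2,\ k\cdot p\ge0\}$. This is a locally uniform limit of finite minima, so it is an $L$-Lipschitz $q$-supersolution. It has the same lower bound as $w$. It vanishes at $z-k$ whenever $k\cdot p\ge0$, so $W\le C'$ on $\{p\cdot y\le0\}$ for some $C'>0$. By Lemma~\ref{l.glue} we may replace $W$ by its minimum with $p\cdot y+C'$ on $\{p\cdot y>0\}$, and with $(y\cdot p/|p|+C')_+$ on $\{p\cdot y<0\}$. The result satisfies \eqref{e.planelike}.
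\end{proof}

\begin{corollary}\label{c.large}
For each $\eta>0$ there is $N=N(\eta,q)$ with the following property. Let $u_\ep$ be a minimal supersolution of \eqref{e.periodic} in $B_1(x_0)$ with $u_\ep(x_0)=0$, and let $N\ep\le r\le1/N$. Then in $B_r(x_0)$ the function $u_\ep$ is within $\eta r$ of a function of the form \eqref{e.oneD}.
\end{corollary}

\begin{proof}
Otherwise take counterexamples with $N\to\infty$ and rescale $B_r(x_0)$ to $B_1$. By Lemma~\ref{l.lip} and Proposition~\ref{p.periodic}, a subsequence converges to an entire limit solution that vanishes at $0$. By Theorem~\ref{t.entire} the limit has the form \eqref{e.oneD}, which is a contradiction.
\end{proof}

\section{Optimal regularity with finitely many pinned directions}\label{s.laminar}

\begin{proof}[Proof of Theorem~\ref{t.laminar}]
Let $\Phi$, $h$ and $H=\Phi(B_3^+)$ correspond to one of the graphs, as in Section~\ref{s.C1}. By Proposition~\ref{p.tangent}, $\theta$ extends continuously to $(-1,1)$. We first claim that
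\begin{equation}\label{e.lower}
\liminf_{\zeta\to\xi_0}\rho(\zeta)\ge0\qquad\text{for }\xi_0\in(-1,1).
\end{equation}
Suppose instead that $x_j\in H$ converge to $\Phi(\xi_0)$ and $|\gd u(x_j)|\to\alpha<1$. Let $z_j\in\pt H$ be nearest to $x_j$, at distance $d_j$. Put $u_j(x)=u(z_j+d_jx)/d_j$ and $H_j=(H-z_j)/d_j$. Since $\pt H$ is $C^1$ near $\Phi(\xi_0)$, after a rotation the sets $H_j$ converge to $\{x_2>0\}$. Any limit of the $u_j$ is nonnegative and harmonic in this half-plane and vanishes on its boundary. So it equals $\alpha x_2$ there.

Take $\alpha<\alpha'<1$, and $\delta>0$ with $\alpha\le\alpha'(1-2\delta)$ and $\alpha'(1+2\delta)\le1$. The function
\[
F=\alpha'\bigl(x_2+\delta(x_1^2-x_2^2-\tfrac12)\bigr)_+
\]
is $1$-Lipschitz in $B_1$ and harmonic where positive. On the upper unit half-circle, $F\ge\alpha x_2+\alpha'\delta/2$. So $F\ge u_j$ on $\pt(H_j\cap B_1)$ for large $j$. Lemma~\ref{l.glue} gives $u_j\le F$ in $H_j\cap B_1$. But $F$ vanishes near $0\in\pt H_j$, while $u_j>0$ in $H_j$. This proves \eqref{e.lower}.

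By \eqref{e.lower} and Lemma~\ref{l.constraint}(2), $\rho$ tends to $0$ at each $\xi\in(-1,1)$ with $Q(ie^{i\theta(\xi)})=1$. Fix $\xi_0$ and let $t=\theta(\xi_0)$. Since $Q=1$ outside a finite set, at each $\xi$ near $\xi_0$ either $\theta(\xi)=t$ or $\rho$ tends to $0$. As $\rho$ is bounded,
\[
\im\,(h-t)^2=2(\theta-t)\rho
\]
tends to zero on the real axis near $\xi_0$. By reflection, $(h-t)^2$ extends holomorphically to a neighborhood of $\xi_0$.

Hence $h-t=(\zeta-\xi_0)^{k/2}h_1(\zeta)$ for an integer $k\ge0$ and a function $h_1$ holomorphic near $\xi_0$, with $h_1\equiv0$ or $h_1(\xi_0)\ne0$. In particular $h$ is $C^{1/2}$ up to the axis. With $\Phi'=e^{ih}$, \eqref{e.bilip} and \eqref{e.hodograph}, this gives the $C^{1,1/2}$ statements. On a short interval on either side of $\xi_0$, the map $\Phi$ is analytic and the real function $(h-t)^2$ has one sign. If it is nonnegative, then $\rho=0$, so $|\gd u|=1$. If it is negative, then $\theta=t$ and $\rho\ne0$, so the image is a facet with $Q(n)>1$.
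\end{proof}

\section{Examples}\label{s.examples}

Definition~\ref{d.super} and the following criterion make sense in every dimension.

\begin{lemma}\label{l.slide}
Let $u$ be a $Q$-supersolution in a bounded open set $U$, harmonic in $\Omega$. Let $\ell$ be affine and positive on $\overline U$. If $\gd u-t\gd\ell\notin D_Q$ in $\Omega$ for all $t>0$, then $u$ is minimal.
\end{lemma}

\begin{proof}
Let $w\le u$ be another supersolution, equal to $u$ outside a compact set. Put $t=\max(u-w)/\ell>0$. The set $\{w=u-t\ell\}$ is a nonempty compact subset of $\Omega$, and $u-t\ell$ touches $w$ from below at each of its points. By hypothesis $w>0$ at these points. So the set is open by the strong maximum principle, which is impossible.
\end{proof}

For example, $\ell=2+x_1$ shows that $|x_2|$ is minimal in $B_1$ for $Q\equiv1$.

\begin{proof}[Proof of Proposition~\ref{p.sharp}]
Let $h=\theta+i\rho$ be holomorphic in $B_1^+$ and continuous up to the axis. Let $\Phi'=e^{ih}$ with $\Phi(0)=0$. Then $\Phi$ is a $C^1$ diffeomorphism on a small closed half-disc. In a small disc about $0$, define $u=\im\Phi^{-1}$ on the image and $u=0$ elsewhere. Then $\gd u\circ\Phi=e^\rho ie^{i\theta}$. A function touching $u$ from below at a free boundary point has gradient on the segment from $0$ to the boundary value of $\gd u$. By Lemma~\ref{l.slide} with $\ell=1$, $u$ is a minimal supersolution provided that, near $0$, the vector $e^\rho ie^{i\theta}$ lies in $D_Q$ on the axis and outside $D_Q$ above it.

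(1) Choose $r_j\in(0,\frac14)$ tending to $0$ with $\omega(\sqrt{r_j})\log(1/r_j)\le4^{-j}$. Let $\mu_j$ be the uniform measure on $[0,r_j]$ of mass $m_j=2^{-j}/\log(1/r_j)$. Let $\mu$ be the sum of the $\mu_j$ and Lebesgue measure on $[-1,1]$. Put
\[
h(\zeta)=\frac i\pi\int\log(\zeta-s)\,d\mu(s)+ic .
\]
The term coming from $\mu_j$ is continuous and is $O(2^{-j})$ on $\overline{B_1^+}$, so $h$ is continuous there. Choose $c\in\R$ so that $e^{\rho(0)}=\sqrt\Lambda$. On the axis, $\theta(\xi)=-\mu((\xi,\infty))$ is strictly increasing. So we may set $Q(ie^{i\theta(\xi)})=e^{\rho(\xi)}$ for small $|\xi|$ and extend $Q$ to a continuous anisotropy.

For $\zeta$ near $0$ above the axis, choose a small real $\xi$ with $\theta(\xi)=\theta(\zeta)$. Since $\re h'>0$ in the upper half-plane,
\[
0<\re\frac{h(\zeta)-h(\xi)}{\zeta-\xi}=\frac{(\rho(\zeta)-\rho(\xi))\im\zeta}{|\zeta-\xi|^2}.
\]
So $\gd u\notin D_Q$ in $\Omega$, and $u$ is minimal. For large $j$ the arc $\Phi([0,r_j])$ has length at most $\sqrt{r_j}$. Along it the normal turns by at least $m_j\ge2^j\omega(\sqrt{r_j})$.

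(2) Take $h=\sqrt\zeta$. On the positive axis $\rho=0$, on the negative axis $\theta=0$, and above the axis both are positive. So $u$ is a minimal supersolution near $0$. The tangent angle of its free boundary is $\sqrt{\xi_+}$.

(3) Let $0<\kappa<1$ with $e^{\kappa\pi}\le\Lambda$, and let $\Phi(\zeta)=\zeta^{1+i\kappa}/(1+i\kappa)$ on the closed upper half-plane. Two distinct points with the same image would have arguments differing by a nonzero multiple of $2\pi/(1+\kappa^2)>\pi$. So $\Phi$ is injective. Its image is the region between two logarithmic spirals. Define $u=\im\Phi^{-1}$ there and $u=0$ elsewhere, and regard $u$ as a function on $\R^3$ independent of $x_3$. In $\Omega$ we have $|\gd u|=e^{\kappa\arg\zeta}\in(1,\Lambda)$.

A function touching $u$ from below has a horizontal gradient of length at most $\Lambda$, so $u$ is a $Q$-supersolution. For $t>0$ the vector $\gd u-te_3$ is not horizontal and is longer than $1$. By Lemma~\ref{l.slide} with $\ell=2+x_3$, $u$ is minimal in $B_1$. Its free boundary winds infinitely often around the $x_3$-axis. As $\kappa\to0$, $\Phi$ tends locally uniformly to the identity, so $u$ and its free boundary converge to $(x_2)_+$ and $\{x_2=0\}$.
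\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS} F. Abedin, W. M. Feldman and K. Stinson, \emph{Variational properties of Perron's extremal solutions in the Bernoulli one-phase problem}, arXiv:2609.14981.

\bibitem{AC} H. W. Alt and L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem{B} J. Becker, \emph{L\"ownersche Differentialgleichung und quasikonform fortsetzbare schlichte Funktionen}, J. Reine Angew. Math. 255 (1972).

\bibitem{BZ} G. Birkhoff and E. H. Zarantonello, \emph{Jets, wakes, and cavities}, Academic Press, 1957.

\bibitem{CL} L. A. Caffarelli and K.-A. Lee, \emph{Homogenization of oscillating free boundaries: the elliptic case}, Comm. Partial Differential Equations 32 (2007).

\bibitem{CS} L. A. Caffarelli and S. Salsa, \emph{A geometric approach to free boundary problems}, Amer. Math. Soc., 2005.

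\bibitem{CLS} H. Chang-Lara and O. Savin, \emph{Boundary regularity for the free boundary in the one-phase problem}, Contemp. Math. 723 (2019).

\bibitem{CrS} W. Craig and B. Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. 50 (1983).

\bibitem{DS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011).

\bibitem{DSS} D. De Silva and O. Savin, \emph{Minimizers of convex functionals arising in random surfaces}, Duke Math. J. 151 (2010).

\bibitem{F} W. M. Feldman, \emph{Limit shapes of local minimizers for the Alt--Caffarelli energy functional in inhomogeneous media}, Arch. Ration. Mech. Anal. 240 (2021).

\bibitem{FH} W. M. Feldman and Z. Huang, \emph{Regularity theory of a gradient degenerate Neumann problem}, arXiv:2406.06614.

\bibitem{FP} W. M. Feldman and N. Po\v{z}\'ar, \emph{On convex comparison for exterior Bernoulli problems with discontinuous anisotropy}, arXiv:2403.07212.

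\bibitem{FS} W. M. Feldman and C. K. Smart, \emph{A free boundary problem with facets}, Arch. Ration. Mech. Anal. 232 (2019).

\bibitem{HHP} L. Hauswirth, F. H\'elein and F. Pacard, \emph{On an overdetermined elliptic problem}, Pacific J. Math. 250 (2011).

\bibitem{KW} N. Kamburov and K. Wang, \emph{Nondegeneracy for stable solutions to the one-phase free boundary problem}, arXiv:2207.12740.

\bibitem{K} I. C. Kim, \emph{Homogenization of a model problem on contact angle dynamics}, Comm. Partial Differential Equations 33 (2008).

\bibitem{RAEW} R. Raj, S. Adera, R. Enright and E. N. Wang, \emph{High-resolution liquid patterns via three-dimensional droplet shape control}, Nature Communications 5 (2014).

\bibitem{S} O. Savin, \emph{$C^1$ regularity for infinity harmonic functions in two dimensions}, Arch. Ration. Mech. Anal. 176 (2005).

\bibitem{Sch} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

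\end{thebibliography}

\end{document}
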